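\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Filling holes in hyperk\"ahler and quaternion-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the boundary value problem for hyperk\"ahler metrics of dimension $4n\geq 8$ with strictly pseudoconvex boundary. Consider a compact strictly pseudoconvex $(4n-1)$-manifold with three closed $2$-forms which at each point look like the restriction of a hyperk\"ahler triple to a hyperplane. We show that it bounds a unique compact hyperk\"ahler space with finitely many symplectic singularities. The data are only assumed to be smooth and need not be close to a known solution. As a consequence, hyperk\"ahler metrics on Stein manifolds extend across compact sets, as holomorphic functions do. Both statements fail in dimension four. Finally, we prove that a quaternion-K\"ahler metric of negative scalar curvature with a free timelike $S^1$-symmetry, given near a compact level set of its moment map, can always be closed up by an orbifold with finitely many further singular points.
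\end{abstract}

\maketitle

\section{Introduction}

Hyperk\"ahler and quaternion-K\"ahler metrics are real-analytic, so they are determined by their germs. The germs of hyperk\"ahler metrics with a rotating $S^1$-symmetry along a fixed submanifold of half dimension were described by B.~Feix \cite{Feix} and D.~Kaledin \cite{Kal}. A.~Bor\'owka \cite{Bor}, building on \cite{BC}, obtained the corresponding description in the quaternion-K\"ahler case. These constructions start at the centre of the manifold and proceed outwards, and they do not say which germs belong to a global object. For positive scalar curvature the complete metrics are now known, by the recent proofs of the LeBrun--Salamon conjecture \cite{OAI,HLW}. For zero or negative scalar curvature there is a natural global question in the opposite direction. Given a metric along a closed hypersurface, can it be continued inwards until it closes up?

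In dimension four it usually cannot. The Cauchy problem for hyperk\"ahler $4$-manifolds was studied by R.~Bryant \cite{Bry}, and J.~Fine, J.~Lotay and M.~Singer \cite{FLS} identified the special deformations of the boundary data which can be filled in. For self-dual Einstein metrics on the ball the obstruction is the positive frequency condition, conjectured by C.~LeBrun and proved by O.~Biquard \cite{Biq2}. In the same paper Biquard found that this obstruction disappears in higher dimensions: small deformations of the standard quaternionic contact sphere bound complete quaternion-K\"ahler metrics. This is the closest earlier result known to us, and it is perturbative.

The aim of this paper is to prove filling theorems with no smallness assumption. We show that in dimension $4n\geq 8$ the obvious necessary conditions on hyperk\"ahler boundary data are sufficient, provided that the boundary is strictly pseudoconvex for one of the complex structures. The filling is unique and has at most finitely many singular points (Theorems \ref{exist} and \ref{unique}). This is the hyperk\"ahler counterpart of the theorems of H.~Rossi \cite{Ros}, L.~Boutet de Monvel \cite{BdM} and R.~Harvey and H.~B.~Lawson \cite{HL} on filling CR manifolds. It implies that hyperk\"ahler metrics have the Hartogs extension property (Theorem \ref{hartogs}), which Ricci-flat K\"ahler metrics do not have. Through the hyperk\"ahler/quaternion-K\"ahler correspondence it also gives a filling theorem for quaternion-K\"ahler metrics of negative scalar curvature with a timelike $S^1$-symmetry (Theorem \ref{qk}). We do not treat quaternion-K\"ahler metrics without symmetry. At singular points we control the K\"ahler potential, but we do not describe the metric completion.

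As in the compact case \cite{Bea}, we first solve a complex Monge--Amp\`ere equation and then prove that the solution is hyperk\"ahler. The difficulty is that the equation accepts only Dirichlet data, whereas we must match the normal derivative as well, so Bochner's method does not apply. We use instead two integrals of the K\"ahler form, of degrees $2n$ and $2$. A version with boundary of the Fujiki relations \cite{Fuj} computes both of them up to boundary terms. In a suitable linear combination, the interior term measures the failure of the metric to be hyperk\"ahler, the boundary term measures the error in the normal derivative, and the two have the same sign. Hence both vanish. The comparison of a pointwise inequality with a cohomological identity is familiar from M.~Verbitsky's work on hyperholomorphic bundles \cite{Ver}.

The paper is organized as follows. Section \ref{pre} collects the background. In Section \ref{cx} we construct the complex space underlying the filling, and in Section \ref{met} the metric. Section \ref{glue} deals with uniqueness, gluing and the Hartogs property. The quaternion-K\"ahler case is treated in Section \ref{sqk}, and Section \ref{ex} contains examples and applications.

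\section{Preliminaries}\label{pre}

Throughout, $n\geq 2$, $m=2n$ is the complex dimension, and $d^c=i(\db-\partial)$. On a singular complex space, smooth functions, smooth strictly plurisubharmonic functions and K\"ahler forms are locally restrictions of such objects from an embedding in $\C^l$.

\subsection{Hyperk\"ahler structures and their boundary values}

On $\C^{2n}$, with coordinates $z_1,w_1,\dots,z_n,w_n$, let
$$\omega^0=\frac i2\sum_j(dz_j\wedge d\bar z_j+dw_j\wedge d\bar w_j),\qquad \sigma^0=\sum_j dz_j\wedge dw_j .$$
By \cite[Lemma 6.8]{Hit1}, a hyperk\"ahler structure is the same as a pair $(\omega,\sigma)=(\omega_1,\omega_2+i\omega_3)$ of closed $2$-forms which is linearly isomorphic to $(\omega^0,\sigma^0)$ at each point. We use the complex structure for which $\sigma$ is holomorphic. Then $\omega$ is a Ricci-flat K\"ahler form, so it is real-analytic in holomorphic coordinates.

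\begin{defn}
A \emph{boundary structure} on a $(4n-1)$-manifold $\Sigma$ is a pair of smooth closed $2$-forms $(\omega_\Sigma,\sigma_\Sigma)$ which at each point is linearly isomorphic to the restriction of $(\omega^0,\sigma^0)$ to the hyperplane $\operatorname{Re}z_1=0$.
\end{defn}

Since $Sp(n)$ is transitive on the unit sphere, every hypersurface of a hyperk\"ahler manifold inherits a boundary structure. For any boundary structure, the kernel $T^{0,1}\Sigma$ of $\sigma_\Sigma$ in $T\Sigma\otimes\C$ has rank $m-1$, and it is involutive because $\sigma_\Sigma$ is closed. Thus $\Sigma$ is a CR manifold. We write $H\subset T\Sigma$ for its Levi distribution, and call the boundary structure \emph{strictly pseudoconvex} if the Levi form is definite.

\begin{defn}
A \emph{filling} of $(\Sigma,\omega_\Sigma,\sigma_\Sigma)$ is a compact connected normal complex space $M$ with smooth strictly pseudoconvex boundary $\Sigma$, together with a compatible hyperk\"ahler structure $(\omega,\sigma)$ on $M_\reg$, such that:
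\begin{itemize}
\item[(i)] $(\omega,\sigma)$ is smooth up to $\Sigma$ and restricts to $(\omega_\Sigma,\sigma_\Sigma)$;
\item[(ii)] $M$ has finitely many singular points, and near each of them $\omega$ has a bounded potential.
\end{itemize}
\end{defn}

Given a holomorphic $2$-form $\sigma$ and a real $(1,1)$-form $\alpha$, put
$$dV=\frac{\sigma^n\wedge\bar\sigma^n}{4^n(n!)^2},\qquad \MA(\alpha)=\frac{\alpha^m}{m!},\qquad Q(\alpha)=\frac{2n\,\alpha^2\wedge\sigma^{n-1}\wedge\bar\sigma^{n-1}}{4^n(n!)^2}.$$

\begin{lemma}\label{amgm}
Suppose that $\sigma$ is nondegenerate and $\alpha>0$. Then $Q(\alpha)>0$. If $\MA(\alpha)=dV$, then $Q(\alpha)\geq dV$, with equality at a point exactly when $(\alpha,\sigma)$ is isomorphic to $(\omega^0,\sigma^0)$ there.
\end{lemma}

\begin{proof}
By the normal form of skew matrices under the unitary group, there are linear coordinates in which $\sigma=\sigma^0$ and $\alpha=\frac i2\sum\lambda_j(dz_j\wedge d\bar z_j+dw_j\wedge d\bar w_j)$ with $\lambda_j>0$. Then $\MA(\alpha)=\prod\lambda_j^2\,dV$ and $Q(\alpha)=\frac1n\sum\lambda_j^2\,dV$. Apply the inequality between the arithmetic and geometric means.
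\end{proof}

\subsection{Strictly pseudoconvex CR manifolds}\label{CR}

Let $\Sigma$ be a compact connected strictly pseudoconvex CR manifold of dimension $2m-1\geq 7$. By \cite{BdM,HL,Ohs}, it bounds a domain $\Omega\Subset Y$ in a normal Stein space with finitely many singular points, all lying in $\Omega$. We write $\Omega=\{\rho<0\}$, where $\rho$ is smooth and strictly plurisubharmonic and $d\rho\neq0$ on $\Sigma$. Smooth CR functions on $\Sigma$ extend to holomorphic functions on $\Omega$, smooth up to the boundary. Any complex manifold with strictly pseudoconvex boundary $\Sigma$ is identified with $\Ob$ near $\Sigma$. Any compact connected normal space with this boundary is a modification of $\Ob$ over finitely many points, by Remmert reduction.

Adding small logarithmic poles to $\rho$ at the singular points and perturbing, we get a proper strictly plurisubharmonic Morse function $\Ob_\reg\to(-\infty,0]$. The critical points of its negative have index at least $m\geq4$. Hence
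\begin{equation}\label{top}
\pi_1(\Sigma)\cong\pi_1(\Ob_\reg),\qquad H^2(\Ob_\reg,\Z)\cong H^2(\Sigma,\Z).
\end{equation}

\begin{lemma}\label{dbar}
Let $X\to\Ob$ be a resolution of singularities, and let $\alpha$ be a smooth $\db$-closed $(0,2)$-form on $X$ which vanishes on $T^{0,1}\Sigma$. Then $\alpha=\db\gamma$ for a smooth $(0,1)$-form $\gamma$ on $X$ which is zero at all points of $\Sigma$.
\end{lemma}

\begin{proof}
Since $m-2\geq1$, the $\db$-Neumann problem on $X$ is regular in bidegree $(m,m-2)$. By Kohn--Rossi duality \cite[Sections 4.3 and 5.1]{FK}, the $(0,2)$-cohomology of the complex of smooth forms vanishing on $T^{0,1}\Sigma$ is dual to $H^{m-2}(X\setminus\Sigma,K_X)$. This group is zero by Grauert--Riemenschneider vanishing, because $\Omega$ is Stein. So $\alpha=\db\gamma$ with $\gamma=a\,\db\rho$ along $\Sigma$, for some smooth function $a$. Replace $\gamma$ by $\gamma-\db(a\rho)$.
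\end{proof}

\subsection{Isolated singularities}\label{sing}

Let $(U,y)$ be a germ of normal isolated singularity of dimension $m\geq4$, and let $\widetilde U\to U$ be a resolution with exceptional fibre $E$. We use the following results.
\begin{itemize}
\item[(S1)] Holomorphic $2$-forms on $U\setminus\{y\}$ extend to $\widetilde U$ \cite{vSS,Fle}.
\item[(S2)] If a nowhere zero holomorphic $m$-form on $U\setminus\{y\}$ extends to $\widetilde U$, then the singularity is canonical, and hence rational \cite{Elk}.
\item[(S3)] The map $H^k(\widetilde U,\widetilde U\setminus E;\R)\to H^k(E,\R)$ is injective for $k\leq m$ \cite{GM}.
\item[(S4)] In the situation of (S2), let $D$ be a Weil $\R$-divisor on $U$. After shrinking $U$, there is a small projective modification $\widehat U\to U$, with $\widehat U$ normal, on which the strict transform of $D$ is $\R$-Cartier and relatively ample.
\end{itemize}
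Here \emph{small} means that no divisor is contracted. For (S4), make $D$ effective by adding principal divisors, pass to a small $\mathbb Q$-factorialization $U'$, and take the log canonical model of $(U',\eps D)$ over $U$ for small $\eps>0$. These models exist by \cite{BCHM} and its analytic version \cite{Fjn}.

\subsection{The hyperk\"ahler/quaternion-K\"ahler correspondence}\label{hkqk}

We recall the correspondence of \cite{Hay,Hit2}, in the form given in \cite{ACDM}; see also \cite{MaSw}. Let $(M,g,J_1,J_2,J_3)$ be hyperk\"ahler, with K\"ahler forms $\omega_a$. Let $Z$ be a Killing field and $f$ a function with
\begin{equation}\label{rot}
\cL_ZJ_1=0,\qquad \cL_ZJ_2=-2J_3,\qquad df=-\iota_Z\omega_1 .
\end{equation}
Then $f/2$ is a K\"ahler potential for each of the complex structures $\cos t\,J_2+\sin t\,J_3$. Suppose that $f<0$, and put $\beta=g(Z,\cdot)$ and $f_1=f-\frac12|Z|^2<0$. Let $P\to M$ be a principal circle bundle with generator $\xi$ and a connection $\eta$ such that $d\eta=\omega_1-\frac12d\beta$. Denote by $Z^h$ the horizontal lift of $Z$. The field $Z_1=Z^h+f_1\xi$ preserves $\eta$ and has no zeros. The tensor
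\begin{equation}\label{qkmetric}
\frac1{2|f|}\Big(g+\frac2{f_1}\eta^2-\frac2f\Big(\big(\eta+\tfrac12\beta\big)^2+\frac14\sum_{a=1}^3(\iota_Z\omega_a)^2\Big)\Big)
\end{equation}
is positive semidefinite with kernel $Z_1$, and it induces a quaternion-K\"ahler metric of negative scalar curvature on the local leaf spaces of $Z_1$. This remains true at the zeros of $Z$, by analyticity. The field $\xi$ descends to a Killing field whose moment map $\mu$ has length a constant multiple of $1/|f|$.

Conversely, let $N$ be a quaternion-K\"ahler manifold of negative scalar curvature with an isometric $S^1$-action. The action lifts to a triholomorphic action on the Swann bundle, which is pseudo-hyperk\"ahler with $4n$ positive and $4$ negative directions.

\begin{defn}
The action is \emph{timelike} at a point of $N$ if the generator of the lifted action has negative square length over this point.
\end{defn}

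With a suitable normalization of $\mu$, this means that $|\xi|<|\mu|$. Suppose that the action is free and everywhere timelike. A nonzero level set $P$ of the hyperk\"ahler moment map is then a circle bundle over $N$, and the hyperk\"ahler quotient $M=P/S^1$ is positive definite. It carries data $(Z,f,P,\eta)$ as above, with $Z\neq0$. The field $Z_1$ generates the circle action of $P\to N$, and \eqref{qkmetric} gives back the metric of $N$ up to a constant factor.

\section{The complex space underlying the filling}\label{cx}

We fix a compact connected strictly pseudoconvex boundary structure $(\Sigma,\omega_\Sigma,\sigma_\Sigma)$ and let $\Omega$ and $\rho$ be as in Section \ref{CR}.

\begin{lemma}\label{sigma}
The form $\sigma_\Sigma$ extends to a holomorphic symplectic form $\sigma$ on $\Omega_\reg$, smooth up to $\Sigma$. This form extends to every resolution, and $\Omega$ has rational singularities.
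\end{lemma}

\begin{proof}
In local holomorphic coordinates $x_a$ the forms $dx_a|_\Sigma$ are a basis of the annihilator of $T^{0,1}\Sigma$. So $\sigma_\Sigma=\sum s_{ab}\,dx_a\wedge dx_b|_\Sigma$ with unique skew coefficients, which are CR functions because $d\sigma_\Sigma=0$. Thus $\sigma_\Sigma$ is a CR section of the sheaf of reflexive $2$-forms. Near $\Ob$ this sheaf is the kernel of a map between free sheaves, so the section extends holomorphically to $\Omega$.

The holomorphic $3$-form $d\sigma$ vanishes along $\Sigma$, hence everywhere. The form $\sigma^n$ has no zeros near $\Sigma$. Its zero divisor is therefore compact, and so it is empty. The remaining claims are (S1) and (S2).
\end{proof}

The class of $\omega_\Sigma$ need not be represented by a K\"ahler form on $\Ob$, so we have to modify this space.

\begin{prop}\label{model}
There are a small projective modification $M\to\Ob$, with $M$ normal, and a closed real $(1,1)$-form $\omega'$ on $M$, with smooth local potentials in the interior and smooth up to $\Sigma$, such that:
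\begin{itemize}
\item[(i)] $\omega'|_\Sigma=\omega_\Sigma$;
\item[(ii)] $\omega'+A\,dd^c\rho$ is a K\"ahler form on $M$ for some constant $A>0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $X_0\to\Ob$ be a resolution. By (S3) with $k=3$, the restriction $H^2(X_0,\R)\to H^2(\Ob_\reg,\R)$ is surjective. Together with \eqref{top}, this gives a closed real $2$-form $\alpha$ on $X_0$ with $\alpha|_\Sigma=\omega_\Sigma$. Its part $\alpha^{0,2}$ is $\db$-closed and vanishes on $T^{0,1}\Sigma$. Write $\alpha^{0,2}=\db\gamma$ as in Lemma \ref{dbar}, and replace $\alpha$ by $\alpha-d(\gamma+\bar\gamma)$. Now $\alpha$ has type $(1,1)$, and its restriction to $\Sigma$ is unchanged.

Let $y$ be a singular point, $U$ a small contractible Stein neighbourhood of $y$, and $\widetilde U\subset X_0$ its preimage. By rationality $H^1(\widetilde U,\cO)=H^2(\widetilde U,\cO)=0$. Hence the class of $\alpha$ on $\widetilde U$ is that of an $\R$-divisor $\widetilde D$, and $\alpha$ differs from the current of integration along $\widetilde D$ by $dd^c$ of a distribution. Apply (S4) to the image $D$ of $\widetilde D$ in $U$. The strict transform of $D$ on $\widehat U$ is a positive combination of relatively ample Cartier divisors. So there is a K\"ahler form $\alpha_y$ on $\widehat U$ which differs from the current of integration along it by $dd^c$ of a distribution. It follows that $\alpha_y-\alpha=dd^c\phi_y$ on $U\setminus\{y\}$, and $\phi_y$ is smooth there.

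Let $M$ be obtained from $\Ob$ by replacing each $U$ by $\widehat U$. Put $\omega'=\alpha+\sum_y dd^c(\chi_y\phi_y)$, where $\chi_y$ is supported in $U$ and equal to $1$ near $y$. Near the fibre over $y$ this form equals $\alpha_y$, and away from these fibres $dd^c\rho>0$. This proves (ii).
\end{proof}

Until the end of Section \ref{met}, $(M,\omega')$ is any pair with the properties in Proposition \ref{model}. As the modification is small, $\sigma$ is nondegenerate on $M_\reg$. By normality, the Poisson bracket of two local holomorphic functions on $M$ is holomorphic.

Let $X\to M$ be the functorial resolution \cite{Wlo}. It is an isomorphism over $M_\reg$, and the preimage $E$ of the singular set is a simple normal crossing divisor. The negative of some effective divisor with support $E$ is relatively ample. Taking the logarithm of the norm of its defining section, we get a smooth function $\lambda\leq0$ on $X\setminus E$ which vanishes near $\Sigma$ and tends to $-\infty$ along $E$. The form $\theta=dd^c\lambda$ extends smoothly to $X$, and we can choose $\lambda$ and $\eps_0>0$ so that
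$$\widetilde\omega=\omega'+A\,dd^c\rho+\eps_0\theta$$
is a K\"ahler form on $X$.

The next argument is due to Kaledin \cite{Kal2}.

\begin{lemma}\label{isol}
The space $M$ has finitely many singular points.
\end{lemma}

\begin{proof}
Let $C$ be an irreducible component of the singular set, and let $E_0$ be a component of $E$ mapping onto $C$. It is a compact K\"ahler manifold. Since $H^2(X\setminus\Sigma,\cO)=0$, the form $\bar\sigma$ is $\db$-exact, and so $\sigma|_{E_0}=0$ by Hodge theory. Let $h$ be a local holomorphic function on $M$. By functoriality its Hamiltonian vector field $v$ lifts to $X$ and is tangent to $E_0$. Restricting the equation $dh=\iota_v\sigma$ to $E_0$, we see that $h$ is locally constant on $C$. Hence $C$ is a point.
\end{proof}

We now prove the two Fujiki relations that we need.

\begin{prop}\label{fujiki}
We have $\int_X\MA(\omega')=\int_XQ(\omega')=\int_XdV$.
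\end{prop}

\begin{proof}
At a point of $M_\reg$ choose linear coordinates with $\sigma=\sigma^0$, and write
$$\omega'=\frac i2\sum_j(dz_j\wedge a_j+dw_j\wedge b_j),\qquad \tau=\sum_ja_j\wedge b_j,$$
where $a_j,b_j$ are $(0,1)$-forms. The $(0,2)$-form $\tau$ is a contraction of $\omega'\otimes\omega'$ with the Poisson bivector, so it does not depend on the coordinates.

Let $x_a$ be holomorphic functions defining a local embedding of $M$. Using a local potential, or the closedness of $\omega'$ at boundary points, we can write $\omega'=\frac i2\sum dx_a\wedge\eta_a$ with smooth $\db$-closed $(0,1)$-forms $\eta_a$. Then $\tau=\frac12\sum\{x_a,x_b\}\,\eta_a\wedge\eta_b$. Hence $\tau$ is smooth and $\db$-closed on $X$.

The flat forms satisfy $\MA(\omega^0)=dV$ and $2n\,(\omega^0)^2\wedge(\sigma^0)^{n-1}=(\sigma^0)^n\wedge\bar\sigma^0$. Apply to these identities the endomorphism of the exterior algebra which fixes $dz_j,dw_j$ and sends $d\bar z_j$ to $a_j$ and $d\bar w_j$ to $b_j$. We obtain
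\begin{equation}\label{tau}
\MA(\omega')=\frac{\sigma^n\wedge\tau^n}{4^n(n!)^2},\qquad Q(\omega')=\frac{\sigma^n\wedge\tau\wedge\bar\sigma^{n-1}}{4^n(n!)^2}.
\end{equation}

At a point of $\Sigma$ we may choose the coordinates so that $\omega'$ and $\omega^0$ also agree on $T\Sigma$. For $v\in T^{0,1}\Sigma$ the $(1,0)$-forms $\iota_v\omega'$ and $\iota_v\omega^0$ then agree on $T\Sigma$, so they are equal. Thus $a_j(v)=d\bar z_j(v)$ and $b_j(v)=d\bar w_j(v)$, and $\tau-\bar\sigma$ vanishes on $T^{0,1}\Sigma$. By Lemma \ref{dbar}, $\tau=\bar\sigma+\db\gamma$ with $\gamma=0$ along $\Sigma$. By Stokes' theorem we may replace $\tau$ by $\bar\sigma$ in the integrals of \eqref{tau}.
\end{proof}

\section{Construction of the hyperk\"ahler metric}\label{met}

\subsection{The Monge--Amp\`ere equation}

We want to solve $\MA(\omega'+dd^c\psi)=dV$ with $\psi|_\Sigma=0$. If $\Ob$ is smooth, this is the classical Dirichlet problem \cite{CKNS,GL}. Similar problems near isolated singularities are treated in \cite{DFS,GGZ}. We give the estimates in the form that we need. We use the following result of \cite[Theorem A]{GGZ}: if a volume form $\nu$ on $\Omega$ has density in $L^p$, for some $p>1$, with respect to $(dd^c\rho)^m$, then $\MA(dd^cv)=\nu$ has a continuous plurisubharmonic solution on $\Ob$ with $v|_\Sigma=0$. It applies to the image of any smooth volume form on $X$.

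Write $dV=e\MA(\widetilde\omega)$ on $X$. The function $e$ is a constant multiple of the squared norm of the holomorphic form $\sigma^n$. For $0<\eps\leq\eps_0/2$ put
$$\omega'_\eps=\omega'+\eps\theta,\qquad dV_\eps=(e+\eps)\MA(\widetilde\omega).$$
The form $\omega'_\eps+A\,dd^c\rho$ is K\"ahler, and $\omega'_\eps=\omega'$ near $\Sigma$.

\begin{prop}\label{ma}
There are smooth functions $\psi_\eps$ on $X$ with
$$\omega_\eps:=\omega'_\eps+dd^c\psi_\eps>0,\qquad \MA(\omega_\eps)=dV_\eps,\qquad \psi_\eps|_\Sigma=0.$$
They are uniformly bounded on $X$. Their derivatives of any order are uniformly bounded on each compact subset of $X\setminus E$, including those that meet $\Sigma$.
\end{prop}

\begin{proof}
We first prove a priori estimates. The constants do not depend on $\eps$, and $\tr$ denotes the trace with respect to $\omega_\eps$.

\emph{Step 1: barriers.} Let $v$ be the solution from \cite{GGZ} for the volume form $\MA(\widetilde\omega)$. For large $C$ the function $A\rho+Cv$ is a subsolution for all $\eps$. For large $A'$ the function $A'\rho$ is a subsolution outside a fixed small neighbourhood of the fibres over the singular points of $\Omega$, and on this neighbourhood it is less than $A\rho+Cv-1$. Hence
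$$\underline\psi=\max(A'\rho,\,A\rho+Cv-1)$$
is a continuous subsolution, equal to $A'\rho$ near $\Sigma$. The comparison principle \cite{BT} gives $\psi_\eps\geq\underline\psi$. Positivity of $\omega_\eps$ gives $\psi_\eps\leq h$, where $h$ solves a fixed equation $\tr_{\widetilde\omega}dd^ch=-C$ with $h|_\Sigma=0$. This bounds $\psi_\eps$ on $X$ and $d\psi_\eps$ along $\Sigma$.

\emph{Step 2: estimates near $\Sigma$.} We differentiate the equation along holomorphic flows, in the spirit of \cite{BT,CKNS}. Let $s$ be the sum of the squared moduli of finitely many holomorphic functions whose common zeros in $\Ob$ are the singular points. By the \L ojasiewicz inequality there are $k$ and $c>0$ with $e\geq cs^k$ and $dd^c\rho\geq cs^k\widetilde\omega$ on $X$. Since $dV_\eps\leq C\MA(\widetilde\omega)$, we also have $\tr\widetilde\omega\geq c$.

By Cartan's Theorem A there is a finite-dimensional real space of real holomorphic vector fields which spans the tangent space at each point of $\Ob_\reg$, and whose members vanish at the singular points to any prescribed order. Let $V$ lie in its unit ball, and let $\dv V$ be the divergence with respect to $dV_\eps$. If the order of vanishing is large enough, then $V$ lifts to $X$, and
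$$\cL_V\omega'_\eps,\qquad \cL_V^2\omega'_\eps,\qquad \dv V,\qquad V(\dv V)$$
are all $O(s^k)$, uniformly in $\eps$. Differentiating the equation once and twice along the flow of $V$ gives
\begin{align*}
\tr dd^c(V\psi_\eps)&=\dv V-\tr\cL_V\omega'_\eps,\\
\tr dd^c(VV\psi_\eps)&\geq V(\dv V)-\tr\cL_V^2\omega'_\eps .
\end{align*}
The right hand sides are bounded in absolute value by $C\tr dd^c\rho$. So $\pm V\psi_\eps+C\rho$ and $VV\psi_\eps+C\rho$ are subharmonic for $\omega_\eps$, and they attain their maxima on $\Sigma$.

The first of these facts bounds $d\psi_\eps$ on a collar of $\Sigma$. The boundary estimate for second derivatives in \cite{CKNS,GL} is local: it depends only on this bound and on the subsolution and the coefficients of the equation in the collar. Thus the Hessian of $\psi_\eps$ is bounded along $\Sigma$. The second fact now bounds the real Hessian from above on the collar, and hence from both sides because $\omega_\eps>0$. The Evans--Krylov and Schauder estimates up to the boundary \cite{CKNS} bound all derivatives on a smaller collar.

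\emph{Step 3: interior estimates.} We use Tsuji's barrier \cite{Tsu}. On $X\setminus E$ we have $\omega_\eps=\widetilde\omega+dd^cw$, where $w=\psi_\eps-A\rho-(\eps_0-\eps)\lambda$. The function $w$ is uniformly bounded from below and tends to $+\infty$ along $E$. Since $dd^c\log(e+\eps)\geq-C\widetilde\omega$, the Ricci form of $\omega_\eps$ is at most $C\widetilde\omega$. The Aubin--Yau inequality \cite{Yau} then gives, for a large constant $B$,
$$\tr dd^c\big(\log\tr_{\widetilde\omega}\omega_\eps-Bw\big)\geq\tr\widetilde\omega-C .$$
The function in brackets attains its maximum on $X\setminus E$. If it does so on $\Sigma$, Step 2 bounds the maximum. If it does so at an interior point, then $\tr\widetilde\omega\leq C$ there, and the equation bounds $\tr_{\widetilde\omega}\omega_\eps$ there. Hence $\tr_{\widetilde\omega}\omega_\eps\leq Ce^{Bw}$ on $X\setminus E$. The interior estimates of \cite{Wan} and Schauder theory complete the bounds.

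Finally, fix $\eps$ and join $\MA(\omega'_\eps+A\,dd^c\rho)$ to $dV_\eps$ by a linear path of volume forms. The estimates above hold along this path, with constants depending on $\eps$. They are now global, because in Step 3 we can use $\omega'_\eps+A\,dd^c\rho$ in place of $\widetilde\omega$ and omit $\lambda$. The continuity method, started at $A\rho$, gives the solution $\psi_\eps$.
\end{proof}

\subsection{The boundary term}

Let $L$ be the positive Hermitian endomorphism of $H$ which represents $dd^c\rho|_H$ with respect to $\omega_\Sigma|_H$. The kernel of $\sigma_\Sigma|_H$ is a complex line in $H$. Let $\ell=\langle Lb,b\rangle$, where $b$ is a unit vector in this line. Put
$$d\nu=\frac{d^c\rho\wedge\omega_\Sigma^{m-1}}{(m-1)!},\qquad G(u)=\int_0^u\big(\det(1+tL)-1-t\ell\big)\,dt .$$
Here $d\nu$ is a positive volume form on $\Sigma$, the determinant is complex, and $G$ depends also on the point of $\Sigma$.

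\begin{lemma}\label{G}
If $1+uL>0$ and $u\neq0$, then $G(u)>0$.
\end{lemma}

\begin{proof}
The rank of $H$ is $m-1\geq3$. For $t>0$ we have $\det(1+tL)\geq1+t\operatorname{trace}L>1+t\ell$. For $u\leq t<0$ all eigenvalues of $1+tL$ lie in $(0,1)$. So the determinant is strictly less than the smallest eigenvalue, which is at most $1+t\ell$. In both cases the integrand has the sign of $t$.
\end{proof}

\begin{lemma}\label{stokes}
Let $\alpha$ be a smooth closed real $(1,1)$-form on $X$ with $\alpha|_\Sigma=\omega_\Sigma$. Let $\psi$ be a smooth function vanishing on $\Sigma$, and write $d\psi=u\,d\rho$ along $\Sigma$. Then $\alpha_\psi=\alpha+dd^c\psi$ satisfies
$$n\int_X\big(Q(\alpha_\psi)-Q(\alpha)\big)+\int_\Sigma G(u)\,d\nu=\int_X\big(\MA(\alpha_\psi)-\MA(\alpha)\big).$$
\end{lemma}

\begin{proof}
On $\Sigma$ we have $d^c\psi=u\,d^c\rho$ and $dd^c\psi=du\wedge d^c\rho+u\,dd^c\rho$. Differentiating along the path $\alpha+r\,dd^c\psi$, $0\leq r\leq1$, and using Stokes' theorem, we get
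\begin{align*}
\int_X\big(\MA(\alpha_\psi)-\MA(\alpha)\big)&=\int_\Sigma\int_0^u\frac{d^c\rho\wedge(\omega_\Sigma+t\,dd^c\rho)^{m-1}}{(m-1)!}\,dt,\\
\int_X\big(Q(\alpha_\psi)-Q(\alpha)\big)&=\int_\Sigma\int_0^u\frac{4n\,d^c\rho\wedge(\omega_\Sigma+t\,dd^c\rho)\wedge(\sigma\wedge\bar\sigma)^{n-1}}{4^n(n!)^2}\,dt .
\end{align*}
Because of the factor $d^c\rho$, only the restrictions of the other forms to $H$ matter. The first integrand is $\det(1+tL)\,d\nu$.

For the second, use the flat model at a point. There $H=\{z_1=0\}$, the vector $b$ spans the $w_1$-axis, and $(\sigma\wedge\bar\sigma)^{n-1}|_H$ is $4^{n-1}((n-1)!)^2$ times the volume form in the variables $z_j,w_j$ with $j\geq2$. Only the $dw_1\wedge d\bar w_1$ component of $\omega_\Sigma+t\,dd^c\rho$ contributes, and the integrand is $\frac1n(1+t\ell)\,d\nu$. Subtracting gives the formula.
\end{proof}

\begin{prop}\label{hk}
There is a bounded function $\psi$, smooth on $M_\reg$ up to the boundary, such that $\psi$ and $d\psi$ vanish along $\Sigma$ and $(\omega'+dd^c\psi,\sigma)$ is a hyperk\"ahler structure on $M_\reg$.
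\end{prop}

\begin{proof}
By Proposition \ref{ma}, a sequence of the functions $\psi_\eps$ with $\eps\to0$ converges smoothly on compact subsets of $M_\reg=X\setminus E$ to a bounded function $\psi$. The form $\omega=\omega'+dd^c\psi$ is K\"ahler on $M_\reg$ and satisfies $\MA(\omega)=dV$. Let $u_\eps$ and $u$ be the functions on $\Sigma$ attached to $\psi_\eps$ and $\psi$ as in Lemma \ref{stokes}. That lemma gives
$$n\int_XQ(\omega_\eps)+\int_\Sigma G(u_\eps)\,d\nu=n\int_XQ(\omega'_\eps)+\int_XdV_\eps-\int_X\MA(\omega'_\eps).$$
By Proposition \ref{fujiki} the right hand side tends to $n\int_XdV$. Since $Q(\omega_\eps)\geq0$, Fatou's lemma yields
$$n\int_{M_\reg}\big(Q(\omega)-dV\big)+\int_\Sigma G(u)\,d\nu\leq0 .$$
The first integrand is nonnegative by Lemma \ref{amgm}. The second is nonnegative by Lemma \ref{G}, because $1+uL$ represents the positive form $\omega|_H$. Hence both vanish identically. By the equality cases of the two lemmas, $(\omega,\sigma)$ is isomorphic to $(\omega^0,\sigma^0)$ at each point, and $u=0$.
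\end{proof}

\begin{thm}\label{exist}
Every compact connected strictly pseudoconvex boundary structure of dimension $4n-1\geq7$ has a filling $M$. The space $M$ is a small modification of the Stein space $\Ob$, and its singular points are symplectic singularities. In particular, if $\Sigma$ bounds a Stein manifold, then $M=\Ob$ is smooth.
\end{thm}

\begin{proof}
Take $(M,\omega')$ from Proposition \ref{model} and $\omega=\omega'+dd^c\psi$ from Proposition \ref{hk}. Since $d^c\psi$ vanishes along $\Sigma$, we have $\omega|_\Sigma=\omega'|_\Sigma=\omega_\Sigma$. The local potentials of $\omega$ are bounded. By Lemma \ref{isol} the singular set is finite, and by Lemma \ref{sigma} the form $\sigma$ extends to a resolution, which is the definition of a symplectic singularity. A small projective modification of a manifold is an isomorphism.
\end{proof}

\section{Gluing along the hypersurface}\label{glue}

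\begin{lemma}\label{uc}
Two hyperk\"ahler structures on a neighbourhood of $\Sigma$ in $\Ob$, compatible with the complex structure and smooth up to $\Sigma$, agree near $\Sigma$ if they induce the same boundary structure.
\end{lemma}

\begin{proof}
The two holomorphic symplectic forms have the same boundary values, so they agree near $\Sigma$. Hence the two K\"ahler forms $\omega$ and $\omega^*$ have the same volume form. Their difference vanishes on $T\Sigma$, so along $\Sigma$ it is a multiple of $d\rho\wedge d^c\rho$. Equality of the volume forms shows that this multiple is zero.

Extend $\omega-\omega^*$ by zero to $\{\rho>0\}$. The result is a closed Lipschitz $(1,1)$-form, so near a point of $\Sigma$ it equals $dd^c\phi$ with $\phi$ of class $C^2$. On $\{\rho>0\}$ the function $\phi$ is the real part of a holomorphic function, which extends across $\Sigma$ by Levi's theorem. Subtracting its real part, we may assume that $\phi=0$ on $\{\rho>0\}$. Extend $\omega$ and $\omega^*$ smoothly across $\Sigma$ as positive forms. Then $\phi$ satisfies the linear elliptic equation
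$$dd^c\phi\wedge\sum_{k=0}^{m-1}\omega^k\wedge(\omega^*)^{m-1-k}=0$$
on both sides of $\Sigma$. By unique continuation \cite{Aro}, $\phi=0$.
\end{proof}

\begin{thm}\label{unique}
The filling in Theorem \ref{exist} is unique up to an isomorphism which is the identity on $\Sigma$. If the boundary structure is induced by an embedding of $\Sigma$ in a hyperk\"ahler manifold $M_0$, then near $\Sigma$ the filling is isomorphic to the pseudoconvex side of $\Sigma$ in $M_0$. Thus it glues analytically to the other side.
\end{thm}

\begin{proof}
The second statement follows from Lemma \ref{uc}. For the first, let $M_1$ and $M_2$ be two fillings. Both are modifications of $\Ob$ over finitely many points. By Lemma \ref{uc} and analyticity, their hyperk\"ahler structures agree outside the fibres over these points.

Choose a common resolution $X'$ which is projective over $\Ob$. The pull-backs of the two K\"ahler forms are positive currents with bounded local potentials. They agree outside an analytic set, so they are equal. The degree of this current on a compact curve is zero if the curve is contracted in $M_i$. Otherwise it is positive, because the image of the curve meets $(M_i)_\reg$. Hence the maps $X'\to M_1$ and $X'\to M_2$ contract the same curves. Their fibres are connected and projective, so the maps have the same fibres. By normality $M_1\cong M_2$.
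\end{proof}

\begin{thm}\label{hartogs}
Let $Y$ be a connected Stein manifold of complex dimension $2n\geq4$, and let $K\subset Y$ be a compact set with connected complement. Every hyperk\"ahler structure on $Y\setminus K$ which is compatible with the complex structure extends uniquely to $Y$.
\end{thm}

\begin{proof}
Choose a connected strictly pseudoconvex domain $\Omega\Subset Y$ with smooth boundary which contains $K$. Its boundary is connected. By Theorem \ref{exist} the induced boundary structure is filled by a hyperk\"ahler structure on $\Ob$. By Lemma \ref{uc} this agrees with the given one near the boundary, so we obtain a hyperk\"ahler structure on $Y$. By analyticity it agrees with the given one on the whole connected set $Y\setminus K$, and it is unique.
\end{proof}

\section{Quaternion-K\"ahler manifolds with an $S^1$-symmetry}\label{sqk}

To use the correspondence of Section \ref{hkqk} we need to extend a rotating symmetry over the filling. The symmetry does not preserve the complex structure in which the hole is filled, so this does not follow directly from uniqueness.

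\begin{prop}\label{sym}
Let $M_0$ be a hyperk\"ahler manifold of dimension $4n\geq8$ with $Z$ and $f$ as in \eqref{rot}. Let $\Sigma$ be a compact connected regular level set of $f$. Then $\Sigma$ is strictly pseudoconvex for $J_2$, and its filling $M$ is the Stein space $\Ob$. The function $f$ extends from a collar to a continuous plurisubharmonic function on $M$. The field $Z$ extends to a complete Killing field on $M_\reg$, and \eqref{rot} holds there.
\end{prop}

\begin{proof}
We use the pair $(\omega_2,\omega_3+i\omega_1)$. Since $\omega_2=\frac12dd^cf$, the hypersurface $\Sigma$ is strictly pseudoconvex, and $f$ is smaller on its pseudoconvex side. Choose a smooth function $f'$ on $\Ob$ which equals $f$ near $\Sigma$ and is constant near the singular points. The pair $(\Ob,\frac12dd^cf')$ has the properties in Proposition \ref{model}. So Proposition \ref{hk} gives a filling on $\Ob$ with K\"ahler form $\frac12dd^c(f'+2\psi)$.

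By Lemma \ref{uc}, $\psi$ is pluriharmonic near $\Sigma$. It vanishes to first order along $\Sigma$, so it is zero near $\Sigma$. Thus $f'+2\psi$ extends $f$, and we denote it by $f$ again. It is a bounded plurisubharmonic solution of a Dirichlet problem to which \cite[Theorem A]{GGZ} applies. By the comparison principle it equals the continuous solution. Define $Z$ on $M_\reg$ by $df=-\iota_Z\omega_1$. By analyticity it is a Killing field and satisfies \eqref{rot}.

It remains to show that the flow $\Phi_t$ of $Z$ is complete. It preserves $f$, so it is complete on each level set which contains no singular point. Suppose that the maximal integral curve through $x$ is defined only on $[0,T)$, with $T<\infty$; negative times are treated in the same way. Then $Z(x)\neq0$, so $df(x)\neq0$. Only finitely many level sets contain singular points. Hence, for a small ball $B$ around $x$, the map $\Phi_T$ is defined on $B^+=B\cap\{f>f(x)\}$.

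This map is holomorphic from $(B^+,J)$ to $M\subset\C^l$, where $J=\cos2T\,J_2-\sin2T\,J_3$. The function $f$ is strictly plurisubharmonic for $J$. By Levi's theorem, after shrinking $B$, the map $\Phi_T$ extends to a holomorphic map $F\colon(B,J)\to M$. Put $y=F(x)$. If $y$ were a regular point, then by continuity $\Phi_{T-t}(x)=\Phi_{-t}(y)$ for small $t>0$, and the integral curve would extend to time $T$. So $y$ is singular, and we may assume that it is the only singular point in $F(B)$.

By analytic continuation from $B^+$, the map $F$ is a local isometry on $B\setminus F^{-1}(y)$ and preserves $Z$ and $f$ there. By continuity $f$ is constant on the analytic set $F^{-1}(y)$. As $f$ is strictly plurisubharmonic, this set is discrete. Thus the germ of $F$ at $x$ is finite and unramified outside $x$, so it gives the universal covering of a punctured neighbourhood of $y$. Its finite group of deck transformations acts holomorphically near $x$, freely outside $x$, and preserves $Z$. Since $Z(x)\neq0$, every element of this group has a fixed set of positive dimension, and so the group is trivial. By normality $y$ is a regular point, which is a contradiction.
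\end{proof}

\begin{thm}\label{qk}
Let $N$ be a quaternion-K\"ahler manifold of dimension $4n\geq8$ and negative scalar curvature, with an isometric $S^1$-action and moment map $\mu$. Let $\Sigma$ be a compact connected component of a level set $\{|\mu|=c\}$ along which the action is free and timelike. Then there are a compact connected space $K$ and a finite subset $\Lambda\subset K$ such that:
\begin{itemize}
\item[(i)] $K\setminus\Lambda$ is a quaternion-K\"ahler orbifold with boundary $\Sigma$ and with an isometric $S^1$-action;
\item[(ii)] a neighbourhood of $\Sigma$ in $K$ is equivariantly isometric to a neighbourhood of $\Sigma$ in $\{|\mu|\leq c\}\subset N$.
\end{itemize}
\end{thm}

\begin{proof}
Replace $N$ by an invariant collar of $\Sigma$ on which the action is free and timelike. Let $(M_0,Z,f,P,\eta)$ be the corresponding hyperk\"ahler data from Section \ref{hkqk}. Then $\Sigma$ corresponds to a compact connected regular level set $\Sigma_0$ of $f$. Since $f<0$ and $|\mu|$ is proportional to $1/|f|$, the side $\{|\mu|\leq c\}$ corresponds to the side on which $f$ is smaller. Let $M$ be the filling of $\Sigma_0$ given by Proposition \ref{sym}. By the maximum principle $f<0$ on $M$, and hence $f_1<0$ on $M_\reg$.

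The closed form $\omega_1-\frac12d\beta$ is defined on $M_\reg$. By the second isomorphism in \eqref{top}, the bundle $P$ extends to $M_\reg$ and has a connection with this curvature. On the collar this connection differs from $\eta$ by a flat connection, which extends to $M_\reg$ by the first isomorphism in \eqref{top}. So we may assume that it extends $\eta$.

The field $Z_1$ is now defined on the extended bundle. It has no zeros, and it is complete because $Z$ is. Over the collar its flow has some period $T$. The time $T$ flow of $Z$ is an isometry which is the identity on the collar, so it is the identity. The time $T$ flow of $Z_1$ is then a gauge transformation which preserves $\eta$ and is trivial over the collar, so it is the identity as well. Thus $Z_1$ generates a locally free circle action on $P$. The quotient is an orbifold, and \eqref{qkmetric} defines on it a quaternion-K\"ahler metric with the symmetry $\xi$. After rescaling, it agrees with $N$ on the collar.

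The ends of $M_\reg$ correspond to the finitely many singular points of $M$. Passing to a circle bundle or to a circle quotient does not change the set of ends. Let $K$ be the end compactification of the quotient, and let $\Lambda$ be the set of added points.
\end{proof}

\section{Examples and applications}\label{ex}

The first example shows that the hypotheses on the dimension and the holonomy are needed.

\begin{example}
On $\C^m\setminus\{0\}$ consider Calabi's Ricci-flat K\"ahler form $dd^c\phi(|z|^2)$, where $\phi'(t)=(1+t^{-m})^{1/m}$ \cite{Cal}. It does not extend to the origin, so Theorem \ref{hartogs} fails for Ricci-flat K\"ahler metrics in every dimension $m\geq2$. For $m=2$ it is the lift of the Eguchi--Hanson metric, which is hyperk\"ahler, so Theorem \ref{hartogs} fails for $n=1$. So does Theorem \ref{exist}. Indeed, a filling of the unit sphere would be a modification of the ball on which $dz\wedge dw$ has no zeros, hence the ball itself, and Lemma \ref{uc} would extend the metric. In our proof, both Lemma \ref{dbar} and Lemma \ref{G} fail for $n=1$.
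\end{example}

\begin{example}
Singular points cannot be avoided. If a finite group $\Gamma\subset Sp(n)$ acts freely on the unit sphere, the filling of $S^{4n-1}/\Gamma$ is the quotient of the flat ball. More generally, by \cite[Corollary 1.3]{Oda}, which strengthens the solution of Kaledin's conjecture in \cite{XZ}, every symplectic singularity is the vertex of a hyperk\"ahler cone. Applying Theorem \ref{unique} to the link, we see that every isolated symplectic singularity of complex dimension at least $4$ occurs in a filling.

The small modification is needed too. For a sphere bundle in Calabi's hyperk\"ahler manifold $T^*\mathbb{CP}^n$, the space $\Ob$ is a neighbourhood of the vertex in the cone of nilpotent matrices of rank at most one, and $M\to\Ob$ contracts the zero section.
\end{example}

\begin{example}
Let $N$ be a quaternion-K\"ahler manifold of negative scalar curvature obtained in \cite{Bor} from a compact connected K\"ahler manifold $S$. Along $S$ we have $\xi=0$ and $\mu\neq0$, so the action is timelike near $S$, and it is free on a punctured neighbourhood of $S$. The nearby level sets of $|\mu|$ are sphere bundles over $S$ and satisfy the hypotheses of Theorem \ref{qk}, with $K$ a disc bundle. The theorem says that, for $n\geq2$, a metric given only near such a level set always has an interior, although this interior need not be a disc bundle.
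\end{example}

\subsection*{Ends}
A strictly convex hypersurface of a K\"ahler manifold is strictly pseudoconvex. Hence, by Theorem \ref{unique}, any complete hyperk\"ahler manifold of dimension at least $8$ with compact connected strictly concave boundary is part of a space without boundary. This space is complete outside any neighbourhood of its finitely many singular points. This applies, for instance, to any hyperk\"ahler end which is asymptotic in $C^1$ to a cone with smooth connected link, whatever the rate of convergence.

Similarly, suppose that in Theorem \ref{qk} the outer side $\{|\mu|\geq c\}$ is a complete manifold with boundary $\Sigma$. Gluing it to $K$ gives a quaternion-K\"ahler orbifold without boundary, complete outside any neighbourhood of $\Lambda$. In particular, consider the collar which Biquard \cite{Biq1} attaches to a compact real-analytic quaternionic contact manifold. If it has an $S^1$-symmetry and a cross-section satisfying the hypotheses of Theorem \ref{qk}, with $|\mu|$ increasing towards infinity, then the quaternionic contact manifold is the conformal infinity of such a space. Whether this holds without any symmetry is not decided by our method.

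\end{document}
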